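\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introconj}[introthm]{Conjecture}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbf{E}_{6}}
\newcommand{\Fs}{\mathbf{F}_{4}^{\mathrm{s}}}
\newcommand{\Fc}{\mathbf{F}_{4}^{\mathrm{c}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
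\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\ty}[2]{\mathrm{#1}_{#2}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\EP}{\mathrm{EP}}
\newcommand{\der}{\mathrm{der}}

\begin{document}
\title{Poles of Eisenstein series and functorial descent\\ from $\mathbf{E}_{6}$ to $\mathbf{F}_{4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\bE$ be the adjoint group of type $\ty{E}{6}$ attached to an Albert algebra over a number field, for example the split one. Langlands functoriality predicts that a cuspidal representation $\pi$ of $\bE$ whose degree $27$ L-function has a pole at $s=1$ comes from $\ty{F}{4}$. We prove this when $\pi$ has a Steinberg component, and with no local hypothesis when $\pi$ is not already a transfer from a group of classical type. Neither genericity nor multiplicity one is assumed. The main step applies to any maximal parabolic subgroup of any semisimple group: a pole of a cuspidal Eisenstein series in the right half-plane forces the Weyl element to act by a scalar on the multiplicity space of the inducing representation. This makes the representation visible in the twisted trace formula. We give applications to the definite form of $\ty{F}{4}$, to periods on $\ty{E}{6}$, and to the degree $56$ L-function of $\ty{E}{7}$.
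\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
The functorial constructions of automorphic representations of $\ty{F}{4}$ known so far mostly start from much smaller groups. Shan \cite{Shan} lifts elliptic cusp forms to the definite form of $\ty{F}{4}$ by means of the minimal representation of $\ty{E}{7}$, which comes from a character of the Siegel Levi subgroup. In this paper we put a cuspidal representation on the same Levi subgroup, and obtain automorphic representations of $\ty{F}{4}$ by descent from the larger group $\ty{E}{6}$.

\subsection{Motivation from Langlands functoriality}
We use the following notation:
\begin{itemize}
\item $F$ is a number field with ring of adeles $\A$, and $\Fs$ is the split $F$-group of type $\ty{F}{4}$.
\item $\bE$ is the adjoint group of type $\ty{E}{6}$ attached to an Albert $F$-algebra $J$ (\S\ref{sec:groups}). It is split when $J$ is split.
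\item For a cuspidal representation $\pi$ of $\bE$, $\rL^{S}(\pi,s)$ is the partial L-function for a $27$-dimensional irreducible representation of the dual group $\ty{E}{6}(\C)$. Here $S$ is any finite set containing the archimedean places and those where $\pi$ is ramified. This function is meromorphic on $\C$ \cite{Lan71}.
\end{itemize}
The stabilizer of a generic vector in the $27$-dimensional representation is
\begin{equation}\label{eq:emb}
\ty{F}{4}(\C)\hookrightarrow\ty{E}{6}(\C),
\end{equation}
and the stabilizer of any other non-zero vector lies in a proper parabolic subgroup. Langlands' principle that poles detect functorial images \cite{Lan04} therefore suggests:

\begin{introconj}\label{conj}
If $\pi$ is not CAP and $\rL^{S}(\pi,s)$ has a pole at $s=1$, then $\pi$ is a weak lift, under \eqref{eq:emb}, of an automorphic representation of $\Fs$.
\end{introconj}

Statements of this kind are known for descent from $\mathbf{GL}_{n}$ to classical groups \cite{GRS,Art13}. For $\ty{G}{2}$ they have been obtained from $\mathbf{PGSp}_{6}$ by theta correspondence \cite{GJ,GS}, and from $\mathbf{GL}_{7}$ by automorphic descent \cite{HL}. For $\ty{E}{6}$, Ginzburg \cite{Gin} studies the L-function of a generic $\pi$ through a Rankin--Selberg integral, and Pollack, Wan and Zydor \cite{PWZ} derive its pole from a period. To our knowledge, no earlier result produces a representation of $\ty{F}{4}$ from the pole.

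We say that $\pi$ has \emph{classical origin} if it is a weak transfer from a group whose root system has no exceptional component (Definition \ref{def:source}). Our main result is the following.

\begin{introthm}\label{A}
(Theorems \ref{thm:main} and \ref{thm:St}) Let $\pi$ be a cuspidal representation of $\bE$ such that $\rL^{S}(\pi,s)$ has a pole at $s=1$, or anywhere in $\mathrm{Re}(s)>0$.
\begin{enumerate}
\item If $\pi$ does not have classical origin, then it is a weak lift of a cuspidal representation of $\Fs$.
\item If $\pi_{v}$ is the Steinberg representation for some finite place $v$, then $\pi$ is a weak lift of a cuspidal representation $\sigma$ of $\Fs$ such that $\sigma_{v}$ is the Steinberg representation.
\end{enumerate}
\end{introthm}

Over $\Q$ and in regular weight, the representation $\sigma$ in (2) can be taken on the definite group of \cite{Shan} (Corollary \ref{cor:definite}).

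The symmetric variety $(\ty{A}{1}\times\ty{A}{5})\backslash\ty{E}{6}$ has dual group $\ty{F}{4}(\C)$, so the conjectures of Sakellaridis--Venkatesh \cite{SV} predict that its distinguished representations come from $\ty{F}{4}$. Together with \cite{PWZ}, our method gives:

\begin{introcor}\label{B}
(Corollary \ref{cor:period}) The conclusions (1) and (2) hold for every globally generic cuspidal representation of the split group $\bE$ with a non-zero $(\ty{A}{1}\times\ty{A}{5})$-period.
\end{introcor}

\begin{rmk}
Theorem \ref{A} does not settle Conjecture \ref{conj} for representations of classical origin with no Steinberg component. Nor do we prove the converse, which amounts to the non-vanishing at $s=1$ of the degree $26$ L-function of $\ty{F}{4}$.
\end{rmk}

\subsection{Strategy towards Theorem \ref{A}}
The group $\Fs$ is a twisted endoscopic group for the outer automorphism $\theta$ of $\bE$, and the pole implies $\pi\circ\theta\simeq\pi$. However, $\pi$ enters the twisted trace formula weighted by the trace of $\theta$ on its multiplicity space
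\[\fm_{\pi}=\operatorname{Hom}_{\bE(\A)}\bigl(\pi,\rL^{2}_{\mathrm{cusp}}([\bE])\bigr).\]
For $\mathbf{GL}_{n}$ this space is a line. For $\bE$ its dimension is unknown, so the trace might be zero. Whittaker coefficients do not help, since they see at most one copy of $\pi$.

We show that the pole itself excludes this cancellation.

\begin{introthm}\label{C}
(Theorem \ref{thm:scalar}) Let $\bP=\bM\bN$ be a maximal parabolic subgroup of a semisimple $F$-group $\bG$, and let $\pi$ be a cuspidal representation of $\bM$ whose Eisenstein series has a pole in $\mathrm{Re}(s)>0$. Then the automorphism $\theta$ of $\bM$ given by the non-trivial relative Weyl element acts on $\fm_{\pi}$ by a non-zero scalar.
\end{introthm}

The residue of the intertwining operator is the tensor product of the action of $\theta$ on $\fm_{\pi}$ with an operator that depends only on the abstract representation $\pi$. It is also positive semi-definite, and this is possible only if the first factor is a scalar. Theorem \ref{A} follows by taking the Siegel parabolic subgroup of $\ty{E}{7}$ and applying the stable twisted trace formula.

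\begin{rmk}
The positivity of the residue is due to Langlands. Lapid and Rallis \cite{LR} used it to determine the sign of central L-values. The link between poles of intertwining operators and twisted endoscopy was found, over $p$-adic fields, by Shahidi \cite{Sha92,Sha00}. Gan, Shin and Takanashi \cite{GST}, extending an argument of Arthur, rule out a different cancellation, between endoscopic groups, which arises for transfer in the opposite direction.

We use the stabilization of the trace formula by Arthur \cite{Art03} and M\oe glin--Waldspurger \cite{MW16}. Its last hypothesis, the weighted fundamental lemma, is proved in the recent preprint of Halleck-Dub\'e \cite{HD}; see also the introduction of \cite{GST}. Theorem \ref{C} does not depend on it.
\end{rmk}

\subsection{Other parabolic subgroups}
The same argument gives a global counterpart of Shahidi's results for all quasi-split groups.

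\begin{introthm}\label{D}
(Theorem \ref{thm:general}) In the situation of Theorem \ref{C}, suppose that $\bG$ is quasi-split and that $\pi$ is not CAP. Then $\pi$ is a weak transfer along a homomorphism that factors through an elliptic twisted endoscopic datum for $(\bM,\theta)$.
\end{introthm}

For the Heisenberg parabolic subgroup of $\ty{E}{8}$ this yields:

\begin{introthm}\label{E}
(Theorem \ref{thm:E7}) Let $\pi$ be a cuspidal representation of the split similitude group $\mathbf{GE}_{7}$ with non-trivial central character. If its partial L-function of degree $56$ has a pole at $s=1$, then $\pi$ is a weak transfer from a group of type $\ty{E}{6}$, or has classical origin.
\end{introthm}

The paper is organized as follows. Section \ref{sec:prelim} introduces the groups and their endoscopic data, and Section \ref{sec:local} contains the local computation needed at a Steinberg place. Theorem \ref{C} is proved in Section \ref{sec:Eis}, and Theorems \ref{D} and \ref{E} in Section \ref{sec:TF}. Section \ref{sec:descent} treats the descent to $\ty{F}{4}$.

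\section{Preliminaries on exceptional groups}\label{sec:prelim}
In this section we fix the groups, list their elliptic endoscopic data, and define weak transfers.

\subsection{The groups of type $\ty{E}{6}$ and $\ty{E}{7}$}\label{sec:groups}
Let $J$ be an Albert $F$-algebra. The following constructions are recalled in \cite[\S\S2.3--2.4]{Shan} for the Euclidean Albert $\Q$-algebra, and the formulas are the same for any $J$.

Let $\bM_{J}$ be the group of similitudes of the cubic norm of $J$. Its center is $\mathbf{G}_{\mathrm{m}}$, and we put
\[\bE:=\bM_{J}/\mathbf{G}_{\mathrm{m}}.\]
This is an inner form of the split adjoint group of type $\ty{E}{6}$. It is split at every finite place, because $J$ is. By Hilbert's Theorem 90, automorphic forms on $\bE$ are the same as automorphic forms on $\bM_{J}$ with trivial central character.

The group $\bM_{J}$ is a Levi subgroup of the Siegel parabolic subgroup $\bP_{J}$ of a simply connected group $\bH_{J}^{1}$ of type $\ty{E}{7}$. There is an element $\iota\in\bH^{1}_{J}(F)$ that conjugates $\bP_{J}$ to its opposite and acts on $\bM_{J}$ by the inverse transpose for the trace form of $J$. It induces an outer involution $\theta$ of $\bE$. The twisted space $\bE\theta$ is the non-identity component of $\operatorname{Aut}(\bE)$.

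\subsection{Endoscopic data}
Let $\bG$ be a connected reductive $F$-group with an automorphism $\theta$ of finite order, possibly trivial. Let $\widehat{\theta}$ be the dual pinned automorphism of $\widehat{\bG}$. An endoscopic datum $\fe$ for $(\bG,\theta)$ includes a semisimple element $\widetilde{s}\in\widehat{\bG}\widehat{\theta}$ and a subgroup $\cH_{\fe}\subseteq{}^{L}\bG$ \cite[\S2.1]{KS}. This subgroup is an extension of the Weil group $W_{F}$ by the connected centralizer of $\widetilde{s}$, and it commutes with $\widetilde{s}$ up to a locally trivial cocycle with values in $Z(\widehat{\bG})$.

If $\bG$ is an inner form of a split group, the cocycle is a locally trivial homomorphism, hence trivial. In that case
\begin{equation}\label{eq:cent}
\cH_{\fe}\subseteq Z_{\widehat{\bG}}(\widetilde{s})\times W_{F}.
\end{equation}

\begin{lemma}\label{lem:data}
Let $(\bG,\theta)$ be $(\bE,\theta)$, or a group of type $\ty{F}{4}$ with $\theta=1$. Every elliptic endoscopic datum has $\cH_{\fe}=\widehat{\bH}\times W_{F}$ with $\bH$ split and semisimple. Apart from the \emph{principal datum}, for which $\widetilde{s}=\widehat{\theta}$ and $\bH=\Fs$, the type of $\widehat{\bH}$ is:
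\begin{itemize}
\item $\ty{C}{4}$, $\ty{B}{3}\times\ty{A}{1}$, $\ty{A}{3}\times\ty{A}{1}$ or $\ty{A}{2}\times\ty{A}{2}$ in the case of $(\bE,\theta)$;
\item $\ty{B}{4}$, $\ty{C}{3}\times\ty{A}{1}$, $\ty{A}{3}\times\ty{A}{1}$ or $\ty{A}{2}\times\ty{A}{2}$ in the case of $\ty{F}{4}$.
\end{itemize}
\end{lemma}
\begin{proof}
The dual group is simply connected, so $Z_{\widehat{\bG}}(\widetilde{s})$ is connected \cite[Theorem 8.1]{Ste} and \eqref{eq:cent} is an equality. Thus $\bH$ is split, and ellipticity means that it is semisimple. The classes of elements with semisimple centralizer correspond to the vertices of the affine diagrams $\ty{E}{6}^{(2)}$ and $\ty{F}{4}^{(1)}$, and the centralizer is found by deleting the vertex \cite[Chapter 8]{Kac}.
\end{proof}

For $(\bE,\theta)$, the principal datum gives the embedding \eqref{eq:emb}.

\subsection{Weak transfers}
A \emph{class} for $\bG$ is a family $c=(c_{v})$ of semisimple $\widehat{\bG}$-conjugacy classes in $\widehat{\bG}\rtimes\mathrm{Frob}_{v}$, given for almost all $v$. Families that agree almost everywhere are identified. The Satake parameters of an automorphic representation $\pi$ form a class $c(\pi)$.

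\begin{defi}\label{def:source}
A \emph{source} for $\bG$ is a triple $(\bH,\cH,\xi)$, where:
\begin{itemize}
\item $\bH$ is a connected reductive $F$-group;
\item $\cH\subseteq{}^{L}\bH$ is a closed subgroup with $\widehat{\bH}_{\der}\subseteq\cH$ and $Z(\widehat{\bH})\cH={}^{L}\bH$;
\item $\xi:\cH\to{}^{L}\bG$ is a continuous homomorphism over $W_{F}$, algebraic on $\cH\cap\widehat{\bH}$.
\end{itemize}
A class $c'$ for $\bH$ \emph{maps to} $c$ if, for almost all $v$, there is $x_{v}\in c'_{v}\cap\cH$ with $\xi(x_{v})\in c_{v}$. The class $c$, or a representation with this class, is a \emph{weak transfer} from the source if $c(\sigma)$ maps to $c$ for some automorphic representation $\sigma$ of $\bH$. It has \emph{classical origin} if this holds for some $\bH$ whose root system has only components of types $\mathrm{A},\mathrm{B},\mathrm{C},\mathrm{D}$.
\end{defi}

When $\cH={}^{L}\bH$ this is the usual weak lift. We allow other $\cH$ because $\cH_{\fe}$ is not always an L-group. In general it embeds in the L-group of a $z$-extension $\bH_{\fe}$ of the endoscopic group \cite[\S2.2]{KS}, and so every endoscopic datum gives a source $(\bH_{\fe},\cH_{\fe},\xi_{\fe})$. No extension is needed in Lemma \ref{lem:data}.

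A cuspidal representation $\pi$ of $\bG$ is \emph{CAP} if it is a weak lift of an automorphic representation of a proper Levi subgroup of $\bG$. Cuspidal representations are always taken to be unitary and trivial on the identity component of the real points of the maximal split central torus of $\operatorname{Res}_{F/\Q}\bG$. We write $[\bG]$ for the quotient of $\bG(F)\backslash\bG(\A)$ by this vector group.

\section{Local endoscopic transfer}\label{sec:local}
In this section $v$ is a finite place, and $(\bG,\theta)$ is one of the pairs of Lemma \ref{lem:data}. The group $\bG$ is split over $F_{v}$. The arguments follow those of Kottwitz \cite{Kot} and Labesse \cite[\S3.9]{Lab} for inner forms and base change.

\subsection{Euler--Poincar\'e functions}
The centralizer $\bT_{\delta}$ in $\bG$ of a strongly regular element $\delta\in\bG\theta$ is the group of fixed points of $\delta$ on a maximal torus. It is a torus, since $\delta$ permutes a basis of the character group, namely the simple roots. We call $\delta$ \emph{elliptic} if $\bT_{\delta}$ is anisotropic.

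The action of $\bG(F_{v})\theta$ on the building defines a function $f^{\EP}_{\bG}\in C_{c}^{\infty}(\bG(F_{v})\theta)$ with the following properties.

\begin{prop}\label{prop:EP}
\cite[\S2]{Kot}, \cite[\S8]{BLS}, \cite[\S3]{CC}
\begin{enumerate}
\item The orbital integral of $f^{\EP}_{\bG}$ at a strongly regular $\delta$ is $\vol(\bT_{\delta}(F_{v}))^{-1}$ if $\delta$ is elliptic, and $0$ otherwise.
\item The twisted trace of $f^{\EP}_{\bG}$ on a $\theta$-stable irreducible representation is the Lefschetz number of $\theta$ on its continuous cohomology.
\end{enumerate}
\end{prop}

By Casselman's theorem \cite[XI.3]{BW}, the only irreducible unitary representations with non-zero cohomology are the trivial and the Steinberg representations. Each has one-dimensional total cohomology, so its Lefschetz number is non-zero.

\subsection{Their transfers}
\begin{prop}\label{prop:transfer}
The transfer of $f^{\EP}_{\bG}$ to a non-principal datum of Lemma \ref{lem:data} is $0$. Its transfer to the principal datum is a non-zero multiple of $f^{\EP}_{\Fs}$.
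\end{prop}
\begin{proof}
By Proposition \ref{prop:EP} we need only consider elliptic elements. The torus $\bT_{\delta}$ lifts to the simply connected cover of $\bG$: in type $\ty{E}{6}$ this holds because $\theta$ has no non-trivial fixed point on the center $\mu_{3}$. By Kneser's theorem, the map $H^{1}(F_{v},\bT_{\delta})\to H^{1}(F_{v},\bG)$ is therefore trivial. Hence the conjugacy classes in the stable class of $\delta$ are indexed by all of $H^{1}(F_{v},\bT_{\delta})$.

Write $\widetilde{s}=s\widehat{\theta}$ with $s$ in the pinned maximal torus $\widehat{T}$. On the stable class, the transfer factor is a constant times a character $\kappa$ of $H^{1}(F_{v},\bT_{\delta})$ \cite[Theorem 5.1.D]{KS}. This character is given by the image of $s$ in the Galois invariants of
\[\widehat{\bT}_{\delta}=\widehat{T}/(1-\widehat{\theta})\widehat{T}.\]
These invariants form a finite group, as $\delta$ is elliptic. By Tate--Nakayama duality, $\kappa=1$ only if $s\in(1-\widehat{\theta})\widehat{T}$, in which case $\widetilde{s}$ is conjugate to $\widehat{\theta}$. The orbital integrals are constant on the stable class, so the first assertion follows.

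The second assertion needs proof only for $\bE$. For the principal datum $s=1$, every restricted root comes from $\Fs$, and the restricted root system is reduced. The terms of the transfer factor in \cite[\S\S4.2--4.5, 5.3]{KS} are then all trivial, and the factor is constant on matching pairs.

Let $\gamma\in\Fs(F_{v})$ be elliptic and strongly $\bE\theta$-regular. We check that it matches some $\delta$. It determines a geometric conjugacy class in $\bE\theta$ that is defined over $F_{v}$ and has an anisotropic torus as stabilizer. Such a torus has trivial $H^{2}$, so the class acquires a rational point after twisting by some $z\in H^{1}(F_{v},\bE)\simeq\Z/3\Z$. That point is a rational outer automorphism of the twisted group. Hence $z=-z$, so $z=0$.

For matching $\gamma$ and $\delta$ there is an isogeny $\bT_{\delta}\to\bT_{\gamma}$ with kernel $A$ of order $4$. Choose measures that correspond locally under it, and let $C$ be its cokernel on $F_{v}$-points. With cohomology taken over $F_{v}$, we have
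\[\frac{\vol\bT_{\gamma}(F_{v})}{\vol\bT_{\delta}(F_{v})}=\frac{|C|}{|H^{0}(A)|}\]
and an exact sequence
\[0\to C\to H^{1}(A)\to H^{1}(\bT_{\delta})\to H^{1}(\bT_{\gamma})\to H^{2}(A)\to0.\]
By Tate's Euler characteristic formula, the ratio of the two stable orbital integrals is
\[\frac{|H^{1}(\bT_{\delta})|/\vol\bT_{\delta}(F_{v})}{|H^{1}(\bT_{\gamma})|/\vol\bT_{\gamma}(F_{v})}
=\frac{|H^{1}(A)|}{|H^{0}(A)|\,|H^{2}(A)|}=|4|_{v}^{-1},\]
which does not depend on $\gamma$.
\end{proof}

\section{Residues of Eisenstein series}\label{sec:Eis}
In this section we prove Theorem \ref{C}. Here $\bG$ is any semisimple $F$-group, $\bP=\bM\bN$ is a maximal parabolic subgroup, and $\pi$ is a cuspidal representation of $\bM$.

\subsection{Eisenstein series on an isotypic component}
Let $\cA_{\pi}$ be the whole $\pi$-isotypic subspace of $\rL^{2}_{\mathrm{cusp}}([\bM])$. As a Hilbert space,
\[\cA_{\pi}=\fm_{\pi}\otimes\pi,\qquad 0<\dim\fm_{\pi}<\infty.\]
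Fix a maximal compact subgroup $K$ of $\bG(\A)$ in good position. Let $\delta_{\bP}$ be the modulus character, $H_{\bP}$ the Harish-Chandra map and $\varpi$ the fundamental weight of $\bP$.

For a unitary representation $V$ of $\bM(\A)$, let $\mathrm{I}(V)$ be the space of $K$-finite functions $f:\bG(\A)\to V$ with $f(nmg)=\delta_{\bP}(m)^{1/2}\,m.f(g)$. We put
\[\langle f,f'\rangle=\int_{K}\langle f(k),f'(k)\rangle\,dk,\qquad f_{s}(g)=e^{s\langle\varpi,H_{\bP}(g)\rangle}f(g).\]
Then $\mathrm{I}(\cA_{\pi})=\fm_{\pi}\otimes\mathrm{I}(\pi)$, compatibly with inner products. For $f\in\mathrm{I}(\cA_{\pi})$, the Eisenstein series is the meromorphic continuation of
\[E(f,s)(g)=\sum_{\gamma\in\bP(F)\backslash\bG(F)}f_{s}(\gamma g)(1).\]
We say that \emph{the Eisenstein series of $\pi$ has a pole at $s_{0}$} if some $E(f,s)$ does.

\begin{prop}\label{prop:Langlands}
(Langlands; see \cite[IV.1, IV.3]{MW95}) The Eisenstein series of $\pi$ has the same poles as the intertwining operator in its constant term. Suppose that $s_{0}$ is a pole with $\mathrm{Re}(s_{0})>0$. Then:
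\begin{enumerate}
\item The pole is real and simple. There is $w\in\bG(F)$ that normalizes $\bM$ and conjugates $\bP$ to its opposite, and $\pi\circ\theta\simeq\pi$ for $\theta(m)=wmw^{-1}$.
\item Let $\cM(s)$ be the intertwining operator on $\mathrm{I}(\cA_{\pi})$, given for $\mathrm{Re}(s)\gg0$ by
\begin{equation}\label{eq:M}
(\cM(s)f)_{-s}(g)(1)=\int_{\bN(\A)}f_{s}(w^{-1}ng)(1)\,dn.
\end{equation}
Its residue $\cM_{-1}$ at $s_{0}$ is non-zero, and $\langle\cM_{-1}f,f\rangle\geq0$ for all $f\in\mathrm{I}(\cA_{\pi})$.
\end{enumerate}
\end{prop}

The inequality comes from the Maass--Selberg relation, by which $\langle\cM_{-1}f,f\rangle$ is a positive constant times the squared $\rL^{2}$-norm of $\operatorname{Res}_{s=s_{0}}E(f,s)$. It is important that it holds on the whole isotypic component.

\subsection{The action on the multiplicity space}
Keep the hypothesis of Proposition \ref{prop:Langlands}. Write $R$ for right translation, and put $(R_{\theta}\varphi)(m)=\varphi(\theta^{-1}(m))$. This is a unitary operator on $\cA_{\pi}$, and $R_{\theta}R(m)=R(\theta(m))R_{\theta}$.

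Choose a unitary operator $\pi(\theta)$ on $\pi$ with $\pi(\theta)\pi(m)=\pi(\theta(m))\pi(\theta)$. By Schur's lemma,
\begin{equation}\label{eq:u}
R_{\theta}=u\otimes\pi(\theta)
\end{equation}
for a unitary operator $u$ on $\fm_{\pi}$. Another choice of $\pi(\theta)$ multiplies $u$ by a scalar.

\begin{thm}\label{thm:scalar}
(Theorem \ref{C} in \S\ref{sec:intro}) If the Eisenstein series of $\pi$ has a pole in $\mathrm{Re}(s)>0$, then $u$ is a scalar.
\end{thm}
\begin{proof}
Take $\mathrm{Re}(s)\gg0$ and $m\in\bM(\A)$. In \eqref{eq:M}, replace $g$ by $mg$ and $n$ by $mnm^{-1}$. Since $H_{\bP}(w^{-1}mw)=-H_{\bP}(m)$, both sides acquire the factor $\delta_{\bP}(m)^{1/2}e^{-s\langle\varpi,H_{\bP}(m)\rangle}$. Cancelling it gives
\[(\cM(s)f)_{-s}(g)(m)=\int_{\bN(\A)}f_{s}(w^{-1}ng)(w^{-1}mw)\,dn.\]
In other words,
\[(\cM(s)f)_{-s}(g)=R_{\theta}\int_{\bN(\A)}f_{s}(w^{-1}ng)\,dn.\]
The integral acts as the identity on the factor $\fm_{\pi}$. So by \eqref{eq:u},
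\begin{equation}\label{eq:tensor}
\cM(s)=u\otimes B(s),\qquad\text{where}\quad(B(s)x)_{-s}(g)=\pi(\theta)\int_{\bN(\A)}x_{s}(w^{-1}ng)\,dn
\end{equation}
for $x\in\mathrm{I}(\pi)$. Hence $B(s)$ continues meromorphically, and $\cM_{-1}=u\otimes B_{-1}$ with $B_{-1}\neq0$.

By polarization, there is $x\in\mathrm{I}(\pi)$ with $b:=\langle B_{-1}x,x\rangle\neq0$. Let $y\in\fm_{\pi}$ be a unit eigenvector of $u$, with eigenvalue $\zeta$. By Proposition \ref{prop:Langlands},
\[\zeta b=\langle\cM_{-1}(y\otimes x),y\otimes x\rangle\geq0.\]
As $|\zeta|=1$, this gives $\zeta=|b|/b$. Thus the unitary operator $u$ has only one eigenvalue.
\end{proof}

\subsection{Poles of L-functions}
We now specialize to two cases:
\begin{enumerate}
\item[(a)] $\bG=\bH^{1}_{J}$, $\bM=\bM_{J}$, and $\pi$ is a cuspidal representation of $\bE$.
\item[(b)] $\bG$ is split of type $\ty{E}{8}$ and $\bM=\mathbf{GE}_{7}$. Here $\rL^{S}(\pi,s)$ denotes the L-function of degree $56$, and $\omega$ is the central character of $\pi$.
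\end{enumerate}
The following argument is standard; compare \cite{Lan71,Sha81}.

\begin{lemma}\label{lem:pole}
Suppose that $\rL^{S}(\pi,s)$ has a pole at $s_{1}$, where $\mathrm{Re}(s_{1})>0$ in case (a) and $s_{1}=1$ in case (b). Then the Eisenstein series of $\pi$ has a pole in $\mathrm{Re}(s)>0$.
\end{lemma}
\begin{proof}
In both cases an element $w$ as in Proposition \ref{prop:Langlands} exists, and we may take $K_{v}$ hyperspecial at every finite place. It suffices to find a pole of a matrix coefficient of $\int_{\bN(\A)}x_{s}(w^{-1}n)\,dn$ for some $x\in\mathrm{I}(\pi)$.

Take $x=\otimes x_{v}$ spherical outside $S$, and pair the integral with a suitable factorizable vector $\otimes e_{v}$ of $\pi$. By the Gindikin--Karpelevich formula, up to an entire factor with no zeros we obtain
\begin{equation}\label{eq:GK}
r(s)\,\frac{\rL^{S}(\pi,s)}{\rL^{S}(\pi,s+1)}\prod_{v\in S}\Bigl\langle\int_{\bN(F_{v})}x_{v,s}(w^{-1}n)\,dn,\;e_{v}\Bigr\rangle.
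\end{equation}
Here $r(s)=1$ in case (a), and $r(s)=\rL^{S}(\omega,2s)/\rL^{S}(\omega,2s+1)$ in case (b). Depending on conventions, the contragredient L-functions appear instead. This only conjugates the poles, since $\pi$ is unitary.

The Euler product converges in a right half-plane. So there is a largest integer $k\geq0$ such that $s_{0}=s_{1}+k$ is a pole of $\rL^{S}(\pi,s)$. The quotient in \eqref{eq:GK} has a pole at $s_{0}$, and $r(s_{0})$ is finite and non-zero.

For $v\in S$, the local integral continues to a meromorphic family of continuous maps on smooth vectors (see \cite[\S10.1]{Wal} for archimedean $v$). Consider the entire section supported on $\bP(F_{v})w^{-1}\bN(F_{v})$ with value $\phi(n)e$ at $w^{-1}n$, where $\phi\in C_{c}^{\infty}(\bN(F_{v}))$ has integral $1$ and $e\neq0$. Its local integral is the constant $e$. The family therefore has order at most $0$ at $s_{0}$. Since $K_{v}$-finite vectors are dense, we can choose $x_{v}$ and $e_{v}$ so that the local factor in \eqref{eq:GK} has order at most $0$ at $s_{0}$. Then \eqref{eq:GK} has a pole there.
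\end{proof}

\section{Global twisted endoscopy}\label{sec:TF}
In this section we combine Theorem \ref{thm:scalar} with the stable twisted trace formula.

\subsection{The stable trace formula}
Let $\bG$ be a connected reductive $F$-group with an automorphism $\theta$ of finite order. We assume that $\theta=1$, that $\bG$ is adjoint, or that $\theta$ preserves an $F$-pinning; in these cases the endoscopic spaces are ordinary groups. Test functions on $\bG(\A)\theta$ are $K$-finite, and the usual central characters on $z$-extensions are understood.

Let $\nu$ be an infinitesimal character at the archimedean places and $c$ a class for $\bG$. Denote by $I_{\nu,c}^{\bG\theta}$ the corresponding summand of the discrete part of the trace formula \cite{LW}. It is a linear combination of twisted characters of irreducible unitary representations, and it is finite once the level and the $K$-types are fixed. It is the sum of:
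\begin{enumerate}
\item[(T1)] a positive constant times the twisted trace on the $(\nu,c)$-part of $\rL^{2}_{\mathrm{disc}}([\bG])$;
\item[(T2)] a linear combination of twisted characters of constituents, of class $c$, of representations unitarily induced from the discrete spectrum of proper Levi subgroups.
\end{enumerate}
Twisted characters of inequivalent $\theta$-stable irreducible representations are linearly independent.

\begin{thm}\label{thm:STF}
\cite{Art03}, \cite[X.8.1]{MW16}, \cite{LMW}, \cite{HD} For quasi-split groups $\bH$ there are stable distributions $S^{\bH}_{\nu',c'}$ such that
\begin{equation}\label{eq:STF}
I^{\bG\theta}_{\nu,c}(f)=\sum_{\fe}i(\fe)\sum_{(\nu',c')\mapsto(\nu,c)}S^{\bH_{\fe}}_{\nu',c'}(f^{\fe}).
\end{equation}
Here $\fe$ runs over the elliptic endoscopic data, $i(\fe)>0$, and $f^{\fe}$ is a transfer of $f$. For each $f$, only finitely many terms are non-zero. If $\bG$ is quasi-split and $\theta=1$, the datum $\widetilde{s}=1$ contributes $S^{\bG}_{\nu,c}(f)$.
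\end{thm}

Where the references use $K$-spaces, we extend $f$ by zero to the other components.

\begin{lemma}\label{lem:induction}
Let $(\bH,\cH,\xi)$ be a source for $\bG$ with $\bH$ quasi-split. Suppose that $c'$ maps to $c$ and that $S^{\bH}_{\nu',c'}\neq0$. Then $c$ is a weak transfer from a source $(\bH_{1},\cH_{1},\xi_{1})$ such that $\xi_{1}(\cH_{1})\subseteq\xi(\cH)$ and the root system of $\widehat{\bH}_{1}$ is a subsystem of that of $\widehat{\bH}$.
\end{lemma}
\begin{proof}
We use induction on the number of roots of $\bH$. The representations in (T1) and (T2) are automorphic, so we are done if $I^{\bH}_{\nu',c'}\neq0$.

Otherwise \eqref{eq:STF} gives an endoscopic datum $\fe$ for $\bH$, with fewer roots, and a class $c''$ mapping to $c'$ with $S^{\bH_{\fe}}_{\nu'',c''}\neq0$. Every element of $Z(\widehat{\bH})$ is the image under $\xi_{\fe}$ of a central element of $\widehat{\bH}_{\fe}$. It follows that $(\bH_{\fe},\xi_{\fe}^{-1}(\cH),\xi\circ\xi_{\fe})$ is a source for $\bG$.

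For almost all $v$, choose $x\in c'_{v}\cap\cH$ with $\xi(x)\in c_{v}$, and $y\in c''_{v}\cap\cH_{\fe}$ with $\xi_{\fe}(y)\in c'_{v}$. Then $\xi_{\fe}(y)=(zg)x(zg)^{-1}$ for some $z\in Z(\widehat{\bH})$ and $g\in\widehat{\bH}_{\der}$. After conjugating $y$ by a preimage of $z^{-1}$, we have $\xi_{\fe}(y)=gxg^{-1}\in\cH$. So $c''$ maps to $c$, and the induction hypothesis applies.
\end{proof}

\subsection{Non-vanishing of the twisted trace}
\begin{prop}\label{prop:nonzero}
Let $\pi$ be a $\theta$-stable cuspidal representation of $\bG$, with infinitesimal character $\nu$ and class $c$. Suppose that $\theta$ acts on $\fm_{\pi}$ by a scalar $u$, as in \eqref{eq:u}. Then the twisted trace on $\cA_{\pi}$ is a non-zero multiple of the twisted character of $\pi$. If $\pi$ is not CAP, then $I^{\bG\theta}_{\nu,c}\neq0$.
\end{prop}
\begin{proof}
The multiple is $u\dim\fm_{\pi}\neq0$. Residual representations and the representations in (T2) are weak lifts from proper Levi subgroups. So if $\pi$ is not CAP, only the cuspidal spectrum contributes to $I^{\bG\theta}_{\nu,c}$. We conclude by linear independence.
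\end{proof}

Now let $\bP=\bM\bN$ be a maximal parabolic subgroup of a quasi-split semisimple group. When the element $w$ of Proposition \ref{prop:Langlands} exists, we take it to be the Tits representative of the Weyl element that preserves the simple roots of $\bM$. Then $\theta$ has finite order and preserves a pinning of $\bM$.

\begin{thm}\label{thm:general}
(Theorem \ref{D} in \S\ref{sec:intro}) Let $\pi$ be a cuspidal representation of $\bM$ that is not CAP and whose Eisenstein series has a pole in $\mathrm{Re}(s)>0$. Then there are an elliptic endoscopic datum $\fe$ for $(\bM,\theta)$ and a source $(\bH,\cH,\xi)$ such that $\pi$ is a weak transfer from this source, $\xi(\cH)\subseteq\cH_{\fe}$, and the root system of $\widehat{\bH}$ is a subsystem of that of $\widehat{\bH}_{\fe}$.
\end{thm}
\begin{proof}
By Theorem \ref{thm:scalar} and Proposition \ref{prop:nonzero}, the left-hand side of \eqref{eq:STF} for $(\bM,\theta)$ and $c=c(\pi)$ is not identically zero. Apply Lemma \ref{lem:induction} to a non-zero term on the right.
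\end{proof}

\begin{thm}\label{thm:E7}
(Theorem \ref{E} in \S\ref{sec:intro}) Let $\pi$ be a cuspidal representation of $\mathbf{GE}_{7}$ with central character $\omega\neq1$, and let $\mu$ be the similitude character. If $\rL^{S}(\pi,s)$ has a pole at $s=1$, then $\omega^{2}=1$ and $\pi\simeq\pi\otimes(\omega\circ\mu)$. Moreover, $\pi$ has classical origin or is a weak transfer from a group with root system $\ty{E}{6}$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:pole}, the Eisenstein series on $\ty{E}{8}$ has a pole in $\mathrm{Re}(s)>0$. The automorphism $\theta$ is trivial on the derived group and inverts the center, so $\theta(m)=\mu(m)^{-1}m$. The first two assertions thus follow from $\pi\circ\theta\simeq\pi$.

A proper subsystem of $\ty{E}{7}$ is either $\ty{E}{6}$ or has only classical components. This settles the case where $\pi$ is CAP. In the other case we apply Theorem \ref{thm:general}, and we must show that $\widehat{\bH}_{\fe}$ does not have type $\ty{E}{7}$.

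The dual group is $\mathbf{GE}_{7}(\C)$, with $\widehat{\theta}(g)=\mu(g)^{-1}g$. If the centralizer of $\widetilde{s}=s\widehat{\theta}$ has type $\ty{E}{7}$, then $s$ is central and the centralizer is $\ker\mu$. By \eqref{eq:cent}, almost all Satake parameters of $\pi$ then lie in $\ker\mu$. This means that $\omega_{v}=1$ for almost all $v$, contrary to $\omega\neq1$.
\end{proof}

\section{Descent from $\mathbf{E}_{6}$ to $\mathbf{F}_{4}$}\label{sec:descent}
Let $\pi$ be a cuspidal representation of $\bE$, with infinitesimal character $\nu$ and class $c$. We consider the condition:
\begin{equation}\label{eq:P}
\text{the Eisenstein series of $\pi$ on $\bH^{1}_{J}$ has a pole in $\mathrm{Re}(s)>0$.}
\end{equation}
By Lemma \ref{lem:pole}, it holds under the hypothesis of Theorem \ref{A}. By Theorem \ref{thm:scalar} with $w=\iota$, it implies that $\pi$ is $\theta$-stable and that $\theta$ acts on $\fm_{\pi}$ by a scalar.

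\subsection{Representations not of classical origin}
\begin{thm}\label{thm:main}
(Theorem \ref{A}(1) in \S\ref{sec:intro}) If $\pi$ satisfies \eqref{eq:P} and does not have classical origin, then it is a weak lift of a cuspidal representation of $\Fs$.
\end{thm}
\begin{proof}
The proper Levi subgroups of $\bE$ have classical root systems, so $\pi$ is not CAP. By Proposition \ref{prop:nonzero}, $I^{\bE\theta}_{\nu,c}\neq0$.

Subsystems of classical root systems are classical. By Lemmas \ref{lem:data} and \ref{lem:induction}, a non-zero term of \eqref{eq:STF} for a non-principal datum would therefore give $\pi$ classical origin. Hence $S^{\Fs}_{\nu',c'}\neq0$ for some $c'$ mapping to $c$ under \eqref{eq:emb}.

Now apply \eqref{eq:STF} to $\Fs$ and $c'$. The non-principal terms vanish for the same reason, so
\[I^{\Fs}_{\nu',c'}=S^{\Fs}_{\nu',c'}\neq0.\]
The proper Levi subgroups of $\Fs$ also have classical root systems, so neither (T2) nor the residual spectrum contributes. Thus $c'=c(\sigma)$ for a cuspidal representation $\sigma$ of $\Fs$.
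\end{proof}

\subsection{Representations with a Steinberg component}
\begin{lemma}\label{lem:spectral}
Let $(\bG,\theta)$ be as in Lemma \ref{lem:data}, and let $f=f^{\EP}_{\bG}\otimes f^{v}$ for a finite place $v$. Then (T2) vanishes on $f$. Only the following discrete representations contribute to (T1): cuspidal representations that are Steinberg at $v$, and one-dimensional representations that are trivial at $v$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:EP}, a contributing representation is Steinberg or trivial at $v$. Let $\mathbf{Q}$ be a proper parabolic subgroup. The normalized Jacquet modules of these two representations along $\mathbf{Q}$ have central characters $\delta_{\mathbf{Q}}^{1/2}$ and $\delta_{\mathbf{Q}}^{-1/2}$ respectively. Neither is unitary. By Frobenius reciprocity, neither representation is a summand of one unitarily induced from $\mathbf{Q}$, so (T2) vanishes.

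The exponents of a non-zero constant term of a square-integrable automorphic form are negative \cite[I.4.11]{MW95}. This is incompatible with $\delta_{\mathbf{Q}}^{1/2}$, so every copy in the discrete spectrum of a representation that is Steinberg at $v$ is cuspidal. Finally, an automorphic representation that is trivial at $v$ is one-dimensional, by strong approximation for the simply connected cover.
\end{proof}

\begin{thm}\label{thm:St}
(Theorem \ref{A}(2) in \S\ref{sec:intro}) Suppose that $\pi$ satisfies \eqref{eq:P} and that $\pi_{v}$ is Steinberg. Then $\pi$ is a weak lift of a cuspidal representation $\sigma$ of $\Fs$ that is Steinberg at $v$ and whose infinitesimal character maps to $\nu$.
\end{thm}
\begin{proof}
By strong approximation, no component of $\pi$ at a finite place is one-dimensional. Hence $\pi$ is the only representation $\Pi$ in Lemma \ref{lem:spectral} with $\Pi^{v}\simeq\pi^{v}$. Its coefficient is non-zero by Proposition \ref{prop:nonzero}, and so is the Lefschetz number of $\pi_{v}$. By linear independence away from $v$, there is $f^{v}$ with
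\[I^{\bE\theta}_{\nu,c}(f^{\EP}_{\bE}\otimes f^{v})\neq0.\]

Let $h^{v}$ be a transfer of $f^{v}$ to $\Fs$. Apply \eqref{eq:STF} and Proposition \ref{prop:transfer}, first to $(\bE,\theta)$ and then to $\Fs$. We obtain $(\nu',c')\mapsto(\nu,c)$ with
\[I^{\Fs}_{\nu',c'}(f^{\EP}_{\Fs}\otimes h^{v})=S^{\Fs}_{\nu',c'}(f^{\EP}_{\Fs}\otimes h^{v})\neq0.\]

The only one-dimensional automorphic representation of $\Fs$ is the trivial one. Its class maps to that of the trivial representation of $\bE$, because a principal $\mathrm{SL}_{2}$ of $\ty{F}{4}(\C)$ is principal in $\ty{E}{6}(\C)$. So it does not have class $c'$, and Lemma \ref{lem:spectral} gives $\sigma$.
\end{proof}

\subsection{The definite group and periods}
Let $\Fc$ be the $\Q$-group of type $\ty{F}{4}$ that is compact over $\R$ and split over every $\Q_{p}$.

\begin{cor}\label{cor:definite}
In Theorem \ref{thm:St}, suppose that $F=\Q$ and that $\pi_{\infty}$ has the infinitesimal character of an algebraic representation of $\bE$ with regular highest weight $\lambda$. Then $\pi$ is a weak lift of an automorphic representation of $\Fc$ that is Steinberg at $v$.
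\end{cor}
\begin{proof}
View $\lambda$ as a cocharacter of $\widehat{T}$. It is fixed by $\widehat{\theta}$, so it is a regular dominant weight of $\Fs$. The half-sums $\rho$ for the two groups also correspond, so $\sigma_{\infty}$ has infinitesimal character $\nu'=\lambda+\rho$. Every irreducible unitary representation with this infinitesimal character is cohomological \cite{Sal}, and hence is a discrete series representation because $\lambda$ is regular \cite{VZ}.

Let $h_{\infty}$ be the Euler--Poincar\'e function of weight $\lambda$ on $\Fs(\R)$ \cite{CD}. It has the same non-zero trace on all these representations. Put $c'=c(\sigma)$ and $h=h_{\infty}\otimes f^{\EP}_{\Fs}\otimes\mathbf{1}_{U}$, where $U$ is a compact open subgroup away from $v$ that fixes a non-zero vector of $\sigma$. By Lemma \ref{lem:spectral}, all terms of $I^{\Fs}_{\nu',c'}(h)$ have the same sign. Therefore $S^{\Fs}_{\nu',c'}(h)=I^{\Fs}_{\nu',c'}(h)\neq0$.

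Up to a non-zero constant, $h_{\infty}$ is a transfer of the character of highest weight $\lambda$ of $\Fc(\R)$ \cite[\S3]{Kot92}. The two groups agree at all finite places. Applying \eqref{eq:STF}, Proposition \ref{prop:transfer} and Lemma \ref{lem:spectral} to $\Fc$ gives the result.
\end{proof}

For a quaternion $F$-algebra $D$, let $\bH_{D}$ be the subgroup of $D^{\times}\times\mathbf{GL}_{3}(D)$ on which the two reduced norms agree. It maps to the split group $\bE$, with image of type $\ty{A}{1}\times\ty{A}{5}$ \cite[\S1.1.5]{PWZ}.

\begin{cor}\label{cor:period}
(Corollary \ref{B} in \S\ref{sec:intro}) Let $\pi$ be a globally generic cuspidal representation of the split group $\bE$ with a non-zero $\bH_{D}$-period. If $\pi$ has a Steinberg component, or does not have classical origin, then it is a weak lift of a cuspidal representation of $\Fs$. In the first case this representation may be taken Steinberg at the same place.
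\end{cor}
\begin{proof}
By the residue method, Pollack, Wan and Zydor show that a non-zero $\bH_{D}$-period forces the Eisenstein series of $\pi$ on the simply connected group of type $\ty{E}{7}$ to have a pole at $s=1$ \cite[\S\S3, 8]{PWZ}. This is the step from which they deduce the pole of the L-function. So \eqref{eq:P} holds, and Theorems \ref{thm:main} and \ref{thm:St} apply.
\end{proof}

\end{document}
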